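\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\artanh}{\operatorname{artanh}}

\title{The optimal Hersch--Payne--Schiffer constant for convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-th Steklov eigenvalue of a simply connected planar domain of perimeter $L$ satisfies $\sigma_kL\le 2\pi k$, and this is sharp, whereas Weyl's law gives $\sigma_kL\sim\pi k$. We determine the optimal growth constant for convex domains. The supremum of $\sigma_kL$ over this class is $2\pi k/t_0+O(1)$, where $t_0\tanh t_0=1$, so the constant is $5.237\ldots$. We also find the asymptotic shape of the optimal domains: they fill all but a fraction $O(1/k)$ of a rectangle whose aspect ratio is asymptotic to $\pi k/(2t_0)$. The same constant is optimal for polygonal domains, convex or not, with a given number $n\ge4$ of sides. In every higher dimension we show that the Steklov analogue of P\'olya's inequality fails by a constant factor on convex domains, and that optimal convex domains collapse.
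\end{abstract}

\section{Introduction}

For a bounded connected Lipschitz domain $\Omega\subset\R^{d+1}$ with outer normal $\nu$, the Steklov eigenvalues are the numbers $\sigma$ for which
\[
\begin{cases}\Delta u=0&\text{in }\Omega,\\ \partial_\nu u=\sigma u&\text{on }\partial\Omega\end{cases}
\]
has a nonzero solution. We list them with multiplicity as
\[
0=\sigma_0<\sigma_1\le\sigma_2\le\cdots\nearrow\infty .
\]
Background can be found in the surveys \cite{GPs,CGGS}. For a planar domain we write $L$, $D$ and $w$ for the perimeter, the diameter and the minimal width.

This paper asks how large $\sigma_k$ can be on a convex domain of given perimeter when $k$ is large. Here is what was known. For simply connected planar domains, Weinstock \cite{W} for $k=1$, and Hersch, Payne and Schiffer \cite{HPS} for all $k$, proved
\begin{equation}\label{hps}
\sigma_kL\le 2\pi k .
\end{equation}
Girouard and Polterovich \cite{GP} showed that \eqref{hps} is sharp for every $k$, using domains that degenerate to $k$ discs. Without any restriction on the topology the supremum is $8\pi k$, by Girouard, Karpukhin and Lagac\'e \cite{GKL}. On a fixed Lipschitz domain, on the other hand, Weyl's law \cite{KLP} reads
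\begin{equation}\label{weyl}
\sigma_kL\sim\pi k .
\end{equation}
There are remainder estimates for \eqref{weyl} on smooth domains \cite{PS} and on curvilinear polygons \cite{LPPS}, but they depend on the domain. Existence and numerics for convex maximizers of $\sigma_kD$ are treated in \cite{ABHN}. See also the recent papers \cite{GW,P} on upper bounds and \cite{CZ} on the first eigenvalue of polygons.

The domains that saturate \eqref{hps} are far from convex. One might therefore expect convexity to restore the constant $\pi$ uniformly, in analogy with P\'olya's conjecture. One might also expect the optimal shapes to approach a disc, as they do for Dirichlet eigenvalues with a perimeter constraint \cite{BF}. To our knowledge, neither the optimal constant nor the asymptotic shape had been determined. Both expectations turn out to be wrong. We consider three classes of domains:
\begin{itemize}
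\item[(CP)] bounded convex planar domains;
\item[(PD)] polygonal domains, that is, bounded connected planar Lipschitz domains whose boundary consists of finitely many segments;
\item[(CH)] bounded convex domains of $\R^{d+1}$, for any $d\ge1$.
\end{itemize}
Let $t_0=1.19967\ldots$ be the positive solution of $t\tanh t=1$. Our main results are the following.

\begin{theorem}\label{A}
There is a universal constant $C$ such that, for every $k\ge1$,
\[
\frac{2\pi}{t_0}(k-3)\le\sup_{\Omega\in{\rm(CP)}}2\sigma_kD\le\sup_{\Omega\in{\rm(CP)}}\sigma_kL\le\frac{2\pi}{t_0}\,k+C .
\]
\end{theorem}

The next theorem describes all domains that come within a bounded amount of either supremum.

\begin{theorem}\label{B}
Let $A\ge0$ and $k\ge1$. If a domain $\Omega$ in {\rm(CP)} has $L=1$ and $\sigma_k\ge 2\pi k/t_0-A$, then
\[
D=\frac12+O(k^{-1}),\qquad w=\frac{t_0}{\pi k}+O(k^{-2}),\qquad |\Omega|=\frac{t_0}{2\pi k}+O(k^{-2}),
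\]
with implied constants depending only on $A$.
\end{theorem}

Such a domain lies in a rectangle with sides $D$ and $w$, so it fills this rectangle up to a fraction $O(1/k)$ of the area. In the upper bound of Theorem~\ref{A}, convexity can be replaced by a bound on the number of sides.

\begin{theorem}\label{C}
There is a universal constant $C$ such that every domain in {\rm(PD)} with $n$ sides satisfies
\[
\sigma_kL\le\frac{2\pi}{t_0}\,k+Cn\qquad\text{for all }k\ge1 .
\]
\end{theorem}

The lower bound in Theorem~\ref{A} comes from rectangles, so the coefficient of $k$ is again optimal. In the class (CH), let $\omega_d$ be the volume of the unit ball of $\R^d$, and normalize the eigenvalues by their Weyl asymptotics:
\[
\Sigma_k(\Omega):=\frac{W_d\,|\partial\Omega|\,\sigma_k(\Omega)^d}{k},\qquad W_d:=\frac{\omega_d}{(2\pi)^d}.
\]

\begin{theorem}\label{D}
For every $d\ge1$ there is an explicit $\theta_d<1$, given in \eqref{theta}, such that
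\[
\liminf_{k\to\infty}\ \sup_{\Omega\in{\rm(CH)}}\Sigma_k(\Omega)\ge\frac1{\theta_d}.
\]
If $\Omega_k$ are domains in {\rm(CH)} with $|\partial\Omega_k|=1$ and $\liminf_k\Sigma_k(\Omega_k)>1$, then their inradii tend to zero.
\end{theorem}

\begin{rem}
We have $\theta_1=t_0/2$, so for $d=1$ the bound $1/\theta_d$ is the exact limit. We do not know whether this is so for $d\ge2$.
\end{rem}

The number $t_0$ is known from the critical catenoid of Fraser and Schoen \cite{FS}, and from the maximization of higher eigenvalues among rotationally symmetric metrics on an annulus by Fan, Tam and Yu \cite{FTY}. Our lower bounds are the planar counterpart of their flat cylinders. They rest on separation of variables on boxes, for which see \cite{GLPS}. The competition between collapsing and non-collapsing convex sets also appears in the work of Frank and Larson \cite{FL} on Riesz means of the Laplacian.

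The main point is the upper bound, and its proof goes as follows. After scaling, we count the eigenvalues below $1$. By the duality between the Steklov and Robin problems \cite{AM}, this amounts to finding many negative directions of a quadratic form. We look for them separately in a thick part and a thin part of the domain. In the thick part we use interior parallels, a classical device (see \cite{PW}), and obtain $\sqrt3/(2\pi)$ directions per unit of boundary length. In the thin part the two lowest transverse modes give at least $t_0/(2\pi)$ directions per unit of boundary length, with equality only at width $2$. Convexity keeps both the number of pieces and the total variation of the width bounded, which is why the total loss is $O(1)$.

Section~\ref{convex} treats the class (CP) and contains the proofs of Theorems~\ref{A} and~\ref{B}. Theorem~\ref{C} is proved in Section~\ref{polygon} and Theorem~\ref{D} in Section~\ref{high}. Appendix~\ref{app} gives a one-dimensional oscillation estimate. The letter $C$ denotes universal constants that may change from line to line.

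\section{The convex planar framework}\label{convex}

For $u\in H^1(\Omega)$ put
\[
Q(u):=\int_\Omega|\nabla u|^2-\int_{\partial\Omega}u^2 .
\]
Call a subspace \emph{negative} if $Q$ is negative definite on it, and let $N(\Omega)$ be the largest dimension of a negative subspace. By the min-max principle,
\begin{equation}\label{dual}
N(\Omega)=\#\{j\ge0:\sigma_j(\Omega)<1\}.
\end{equation}
This is also the number of negative eigenvalues of the Laplacian with the Robin condition $\partial_\nu u=u$. A sum of negative subspaces whose functions live on disjoint sets is negative.

Consider first the Robin operator on an interval $(-r,r)$. Its negative eigenvalues are $-\xi_+(r)^2$ and, when $r>1$, also $-\xi_-(r)^2$. Here $\xi_+>1$ and $0<\xi_-<1$ are defined by
\begin{equation}\label{xi}
\xi_+\tanh(r\xi_+)=1,\qquad \xi_-\coth(r\xi_-)=1 .
\end{equation}
The eigenfunctions are
\[
e_+(r,t):=\frac{\cosh(\xi_+t)}{\cosh(\xi_+r)},\qquad e_-(r,t):=\frac{\sinh(\xi_-t)}{\sinh(\xi_-r)} .
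\]
We set $\xi_-(r):=0$ for $r\le1$. Note that $\xi_+(1)=t_0$. Finally, define
\[
\delta(r):=\min\{|r-1|,1\},\qquad G(r):=\min\{\xi_+(r),2\}+\min\{\tfrac12,\,2\xi_-(r)^2\}.
\]

\begin{lem}\label{G}
For all $r>0$ we have $G(r)\ge t_0+\delta(r)/4$.
\end{lem}

The next lemma handles thin regions. It does not require $\Omega$ to be convex.

\begin{lem}\label{thin}
Let $J$ be a bounded open interval, and let $f_\pm:J\to[0,8]$ be concave functions with $r:=(f_++f_-)/2>0$. Suppose that
\[
U:=\{(x,y):x\in J,\ -f_-(x)<y<f_+(x)\}
\]
is contained in a bounded Lipschitz domain $\Omega$, and that the graphs of $f_+$ and $-f_-$ lie in $\partial\Omega$. Then there is a negative subspace of functions vanishing outside $U$ whose dimension is at least
\[
\frac1\pi\int_J\Big(t_0+\frac{\delta(r(x))}8\Big)dx-C .
\]
\end{lem}

Now let $\Omega$ be a convex polygon. Let $K$ be the closure of $\{z\in\Omega:\dist(z,\partial\Omega)>2\}$. It is either empty or a convex polygon with interior points. Denote its perimeter by $L_K$, with $L_K=0$ if $K$ is empty.

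\begin{lem}\label{thick}
There is a negative subspace of functions vanishing outside $\{\dist(\cdot,K)<3\}$ whose dimension is at least $\frac{\sqrt3}{2\pi}L_K-4$.
\end{lem}

Choose coordinates in which $p=(0,0)$ and $q=(D,0)$ are the ends of a diameter. Then
\[
\Omega=\{0<x<D,\ -f_-(x)<y<f_+(x)\}
\]
with $f_\pm$ concave and nonnegative, and we put $r:=(f_++f_-)/2$. Let $a:=\dist(p,K)$ and $b:=\dist(q,K)$, both infinite if $K$ is empty. Define
\[
I:=\{x\in(0,D):\ x<a-13\ \text{ or }\ x>D-b+13\}.
\]
This is a union of at most two intervals.

\begin{lem}\label{geo}
Let $z=(x,y)\in\overline\Omega$.
\begin{itemize}
\item[(i)] If $|y|\ge8$, then $\dist(z,K)\le5$.
\item[(ii)] If $x\in I$, then $|y|<8$ and $\dist(z,K)>5$.
\item[(iii)] We have $L\le L_K+2|I|+C$ and $D\le L_K+|I|+C$.
\end{itemize}
\end{lem}

These lemmas give the counting inequality behind Theorems~\ref{A} and~\ref{B}.

\begin{prop}\label{count}
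Every convex polygon satisfies
\[
\pi N(\Omega)\ge\frac{t_0}2\,L+\frac18\Big(L_K+\int_I\delta(r(x))\,dx\Big)-C .
\]
\end{prop}

\begin{proof}[Proof of Lemma~\ref{G}]
For $t>1$, the inequality $t\tanh t>1$ is equivalent to $e^{2t}>(t+1)/(t-1)$. Since $e^{7/3}<13$ and $e^{5/2}>9$, we get $7/6<t_0<5/4$. By \eqref{xi} we have $r=\xi_+^{-1}\artanh(\xi_+^{-1})$, so
\begin{equation}\label{der}
-\frac{dr}{d\xi_+}=\frac r{\xi_+}+\frac1{\xi_+(\xi_+^2-1)} .
\end{equation}
In particular $\xi_+$ is decreasing.

If $r\le1$, then $\xi_+>7/6$ and the right side of \eqref{der} is less than $4$. Hence $\xi_+(r)\ge t_0+(1-r)/4$. As $t_0+1/4<2$, the claim follows.

Let $r>1$. If $\xi_-\ge1/2$, then $G\ge3/2>t_0+1/4$. If $\xi_-<1/2$, then
\[
r-1=\frac{\artanh\xi_-}{\xi_-}-1\le\frac{\xi_-^2}{3(1-\xi_-^2)}\le\frac49\,\xi_-^2 .
\]
For $r\ge1$ we have $\xi_+<5/4$, so the right side of \eqref{der} exceeds $1$, and $\xi_+(r)\ge t_0-(r-1)$. Therefore $G(r)\ge t_0+\frac72(r-1)$.
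\end{proof}

\begin{proof}[Proof of Lemma~\ref{thin}]
Let $J_+$ be the set of points of $J$ at distance more than $16$ from its ends. We may assume that it is nonempty. By concavity, $J_-:=J_+\cap\{r>1\}$ is an interval, possibly empty. Put $m:=(f_+-f_-)/2$ and $s:=|r'|+|m'|$. The functions $f_\pm$ are concave with values in $[0,8]$. Hence each has total variation at most $16$, and $|f_\pm'|\le f_\pm/16$ on $J_+$. So on $J_+$,
\begin{equation}\label{slope}
|r'|\le\frac r{16},\qquad s\le1,\qquad\text{and}\qquad\int_{J_+}s\le32 .
\end{equation}

We need uniform bounds on the transverse modes. Write $e_\pm(r,t)=E_\pm(r,t/r)$.

The number $z=r\xi_+$ solves $z\tanh z=r$, so $z^2$ is a smooth function of $r\in[0,8]$ that vanishes at $0$. Thus $E_+(r,\tau)=\cosh(z\tau)/\cosh z$ is smooth on $[0,8]\times[-1,1]$. Since $E_+(0,\cdot)=1$, we have $|\partial_\tau E_+|\le Cr$.

The relation $r=1+\xi_-^2/3+\xi_-^4/5+\cdots$ shows that $\xi_-^2$ is smooth on $[1,8]$. Thus $E_-$ is smooth on $[1,8]\times[-1,1]$, with $E_-(1,\tau)=\tau$.

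Consequently, in these respective ranges of $r$ and for $|t|\le r$,
\begin{equation}\label{modes}
|\partial_re_\pm|+|\partial_te_\pm|\le C,\qquad n_\pm(r):=\int_{-r}^re_\pm^2\,dt=r\,\hat n_\pm(r),
\end{equation}
where $\hat n_+$ is smooth and positive on $[0,8]$, and $\hat n_-$ is smooth and positive on $[1,8]$.

For $\phi_\pm\in H^1_0(J_\pm)$, extended by zero, define on $U$
\[
u(x,y):=\sum_\pm\phi_\pm(x)\,e_\pm\big(r(x),y-m(x)\big).
\]
The two graphs lie in $\partial\Omega$, so the extension of $u$ by zero belongs to $H^1(\Omega)$. The modes $e_\pm$ are orthogonal Robin eigenfunctions. Hence for each $x$,
\[
\int u_y^2\,dy-u(x,f_+(x))^2-u(x,-f_-(x))^2=-\sum_\pm n_\pm\xi_\pm^2\phi_\pm^2 .
\]
Next, $u_x=\sum_\pm\phi_\pm'e_\pm+R$, and \eqref{modes} gives $\int R^2dy\le Cs^2\sum_\pm n_\pm\phi_\pm^2$. We use $(X+R)^2\le(1+s)X^2+(1+s^{-1})R^2$ where $s>0$; where $s=0$ we have $R=0$. Since arclength on a graph dominates $dx$, we obtain
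\begin{equation}\label{oneD}
Q(u)\le\sum_\pm\int_{J_\pm}n_\pm\Big[(1+s)\phi_\pm'^2-(\xi_\pm^2-Cs)\phi_\pm^2\Big]dx .
\end{equation}

Apply Lemma~\ref{prufer} of the appendix to each of the two forms in \eqref{oneD}, with
\[
\omega=n_\pm\zeta_\pm,\qquad\zeta_+:=\min\{\xi_+,2\},\qquad\zeta_-:=\tfrac12 .
\]
By \eqref{der}, $\zeta_+$ is a Lipschitz function of $r$ with values in $[1,2]$. So $|\omega'|/\omega\le|r'|/r+Cs$. Also
\[
\min\Big\{\frac{\zeta_\pm}{1+s},\frac{\xi_\pm^2-Cs}{\zeta_\pm}\Big\}\ge\min\Big\{\zeta_\pm,\frac{\xi_\pm^2}{\zeta_\pm}\Big\}-Cs ,
\]
and the two minima on the right are the two terms of $G(r)$.

Where $r\ge1/2$, and in particular on $J_-$, we have $|r'|/(2r)\le s$. Where $r<1/2$, \eqref{slope} gives $|r'|/(2r)\le1/32\le\delta(r)/16$. The map $(\phi_+,\phi_-)\mapsto u$ is injective. We therefore get a negative subspace of dimension at least
\[
\frac1\pi\int_{J_+}\Big(G(r)-\frac{\delta(r)}{16}-Cs\Big)dx-2 .
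\]
The result follows from Lemma~\ref{G}, from \eqref{slope} and from $|J\setminus J_+|=32$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{thick}]
We may assume that $K$ is nonempty. The outward normal segments from $\partial K$ to $\partial\Omega$ cover $\Omega\setminus K$. Those issuing from a side of $K$ form a rectangle of height $2$, whose outer side lies in $\partial\Omega$. Those issuing from a vertex $v$ form a region $\mathcal C_v$. This region is a union of triangles with apex $v$, base in a side of $\Omega$, and height at least $2$.

Let $g$ be zero on $K$ and increase affinely from $0$ to $1$ along each normal segment. It is continuous, and affine on each of the rectangles and triangles. For a Lipschitz function $\phi$ on $\partial K$ put $u:=g\cdot(\phi\circ\pi_K)$ outside $K$ and $u:=0$ on $K$, where $\pi_K$ is the nearest point projection.

A rectangle contributes $\int(\frac23\phi'^2+\frac12\phi^2-\phi^2)$ to $Q(u)$, the integral being taken over the corresponding side of $K$. A triangle with base $\ell$ and height $h\ge2$ contributes $\phi(v)^2(\frac{\ell}{2h}-\ell)\le0$. Hence
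\[
Q(u)\le\frac23\int_{\partial K}\Big(\phi'^2-\frac34\phi^2\Big).
\]
The right side is negative definite on the trigonometric polynomials in arclength with frequencies less than $\sqrt3/2$. They form a space of dimension at least $\frac{\sqrt3}{2\pi}L_K-1$.

At most three vertices of $K$ have exterior angle greater than $\pi/2$. We require $\phi$ to vanish at them, which costs at most three dimensions. At any other vertex $v$, with exterior angle $\vartheta$, the region $\mathcal C_v$ lies within distance $2/\cos(\vartheta/2)\le2\sqrt2<3$ of $v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{geo}]
(i) The segment $pq$ is a longest side of the triangle $pqz$, so the angle at $z$ is at least $\pi/3$. Take the point of the bisector of this angle at distance $5$ from $z$. It lies in the triangle, at distance at least $3$ from the line $pq$ and at least $5/2$ from the other two side lines. Thus it belongs to $K$.

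(ii) If $K$ is empty, this follows from (i). Otherwise we may assume by symmetry that $x<a-13$. If $|y|\ge8$, the segment $pz$ contains a point $(x',\pm8)$ with $0\le x'\le x$. Then (i) gives $a\le x+13$, a contradiction. So $|y|<8$ and $|z-p|<a-5$, whence $\dist(z,K)>5$.

(iii) By (i), $\Omega$ lies in the closed $8$-neighbourhood of the convex hull of $K\cup\{p,q\}$. The perimeter of convex sets is monotone under inclusion and additive under Minkowski sums. If $K$ is empty, then $|I|=D$ and $L\le2D+16\pi$. Otherwise the hull lies in the Minkowski sum of $K$ and two segments of lengths $a$ and $b$. Hence
\[
L\le L_K+2a+2b+16\pi,\qquad D\le L_K+a+b .
\]
By (ii), the abscissa of a point of $K$ lies between $a-13$ and $D-b+13$. So the two intervals that define $I$ are disjoint, and $|I|\ge a+b-26$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
By Lemma~\ref{geo}(ii), Lemma~\ref{thin} applies on each component of $I$, and the resulting functions live away from those of Lemma~\ref{thick}. Adding the dimensions gives
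\[
\pi N(\Omega)\ge\frac{\sqrt3}2L_K+t_0|I|+\frac18\int_I\delta(r)-C .
\]
Now use Lemma~\ref{geo}(iii) and $(\sqrt3-t_0)/2>1/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The first inequality is shown in Example~\ref{rect} below, and the second holds because $2D\le L$. For the third, let $\Omega$ be a convex polygon, scaled so that $\sigma_k=1$. Then $N(\Omega)\le k$ by \eqref{dual}, and Proposition~\ref{count} gives $L\le2\pi k/t_0+C$.

A general convex $\Omega$ is handled by approximation. Put the origin in $\Omega$. Cut $\partial\Omega$ at finitely many points into open arcs, on each of which the normal turns by at most $\varepsilon$. Let $\Omega_\varepsilon$ be the inscribed polygon with these vertices, and let $\rho$ and $\rho_\varepsilon$ be the radial functions of the two domains.

Up to sign, $(\log\rho)'$ is the tangent of the angle between the radius and the normal, and this angle stays away from $\pm\pi/2$. The normals of an arc and of its chord differ by at most $\varepsilon$, and $\rho=\rho_\varepsilon$ at the vertices. Hence $\rho_\varepsilon/\rho\to1$ in $W^{1,\infty}$. The radial map $z\mapsto(\rho_\varepsilon/\rho)z$ from $\Omega$ to $\Omega_\varepsilon$ therefore has bi-Lipschitz constant tending to $1$. By the min-max principle $\sigma_k(\Omega_\varepsilon)\to\sigma_k(\Omega)$. The perimeter, diameter, width and area converge as well.
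\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By the same approximation, with $A+1$ in place of $A$, we may assume that $\Omega$ is a polygon. We may also assume that $k$ is large in terms of $A$. Rescale so that $\sigma_k=1$. Then $N(\Omega)\le k$ and $L\ge2\pi k/t_0-A$, so Proposition~\ref{count} gives
\[
L=\frac{2\pi}{t_0}k+O(1),\qquad L_K=O(1),\qquad\int_I\delta(r)=O(1).
\]
Lemma~\ref{geo}(iii) then gives $D=L/2+O(1)$ and $D-|I|=O(1)$.

Suppose that a point of $\Omega$ has $|y|\ge8$. Applying Lemma~\ref{geo}(i) to this point and to a point with $|y|=8$, we get $|y|\le18+L_K$. So $r=O(1)$, and for some $M\ge1$ depending only on $A$,
\[
\int_0^D|r-1|\,dx\le M .
\]
In particular $|\Omega|=2D+O(1)$.

Let the maximum $1+\eta$ of $r$ be attained at $x_0$, say with $x_0\le D/2$. There is $x_1\in[3D/4,D]$ with $r(x_1)\ge1-4M/D$. If $\eta>4M/D$, concavity gives $r\ge1+\eta/2$ on the first quarter of $[x_0,x_1]$, which has length at least $D/16$. In all cases, then, $\eta\le32M/D$.

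The difference body $\overline\Omega-\overline\Omega$ contains the disc of radius $w$ about the origin. So $\overline\Omega$ has a vertical chord of length $w$, and $w\le2+2\eta$. Together with $wD\ge|\Omega|$, this gives $w=2+O(1/k)$. It remains to divide all lengths by $L$.
\end{proof}

\begin{example}[Long rectangles]\label{rect}
Let $\nu_0\le\nu_1\le\cdots$ be the Robin eigenvalues of an interval of length $\ell\ge2$. Since $\xi_+$ is decreasing and $H^1_0$ has codimension $2$ in $H^1$,
\begin{equation}\label{inter}
\nu_0\ge-t_0^2,\qquad\nu_j\ge\big((j-1)\pi/\ell\big)^2\quad(j\ge2).
\end{equation}
For $\ell=2$ the first two eigenvalues are $-t_0^2$ and $0$, and the others are at least $\pi^2/4>t_0^2$.

Let $k\ge4$, $\ell=\pi(k-3)/t_0$ and $\Omega=(0,\ell)\times(-1,1)$. The Robin eigenvalues of $\Omega$ are the sums of those of the two factors. By \eqref{inter}, the transverse eigenvalue $-t_0^2$ produces at most $2+(k-4)$ negative sums. The transverse eigenvalue $0$ produces at most $2$, and the others produce none. Hence $N(\Omega)\le k$, that is, $\sigma_k\ge1$, and
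\[
2\sigma_kD\ge2\ell=\frac{2\pi}{t_0}(k-3).
\]
For $k\le3$ the lower bound of Theorem~\ref{A} is trivial.
\end{example}

\section{The polygonal framework}\label{polygon}

Without convexity, the medial axis takes the place of the diameter. Let $\Omega$ be a polygonal domain with $n$ sides. Consider the Voronoi diagram whose sites are the open sides and the vertices. It is classical \cite{LD,Y} that this diagram has at most $Cn$ edges, each of them straight or parabolic. An edge separating two sides is straight, and its line is an axis of symmetry exchanging the lines of those sides.

\begin{prop}\label{polycount}
We have $N(\Omega)\ge\frac{t_0}{2\pi}L-Cn$.
\end{prop}

Theorem~\ref{C} follows by scaling $\Omega$ so that $\sigma_k=1$, which gives $N(\Omega)\le k$.

\begin{proof}[Proof of Proposition~\ref{polycount}]
From each point of an open side, follow the inner normal until it leaves the Voronoi cell of that side. The open segments obtained in this way are pairwise disjoint, because each of their points has the foot of the segment as its unique nearest boundary point.

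Cut each Voronoi edge in $\Omega$ into at most three pieces, so that on each piece the distance to $\partial\Omega$ is everywhere at least $2$ or everywhere at most $2$. Group the normal segments according to the piece on which they end. This divides $\partial\Omega$, up to finitely many points, into at most $Cn$ intervals. There are three cases.

\emph{The distance is at least $2$.} If the interval has length $\ell$, its normal segments cover a rectangle $(0,\ell)\times(0,2)$. For $\phi\in H^1_0(0,\ell)$, the function $u=\phi(x)(1-y/2)$ on this rectangle satisfies $Q(u)=\frac23\int(\phi'^2-\frac34\phi^2)$. This gives a negative subspace of dimension at least $\frac{\sqrt3}{2\pi}\ell-1\ge\frac{t_0}{2\pi}\ell-1$.

\emph{The distance is at most $2$ and the other site is a vertex.} The interval lies within distance $4$ of that vertex. Its length is thus at most $8$, and we discard it.

\emph{The distance is at most $2$ and the other site is a side.} Choose coordinates in which the piece is $(0,\ell)\times\{0\}$. It carries two boundary intervals, symmetric about the $x$-axis, of total length at most $2\ell$. If $\ell\le4$ we discard them. Otherwise, their angle $\vartheta$ with the axis satisfies $\ell\sin\vartheta\le2$, so $\vartheta\le\pi/6$.

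Let $U$ be the trapezoid between the two side lines over $J=(2,\ell-2)$. Its half-width is at most $2/\cos\vartheta<8$. The normal from a point of $\overline U$ to the nearer side line meets the axis at horizontal distance at most $2\sin\vartheta/\cos^2\vartheta<2$ from that point. Hence $U$ is covered by the piece and the normal segments of the two intervals, and its upper and lower sides lie in these intervals. Lemma~\ref{thin} gives a negative subspace of dimension at least $\frac{t_0}{2\pi}\cdot2\ell-C$.

The subspaces constructed live on disjoint sets. Adding their dimensions proves the proposition.
\end{proof}

\section{The higher dimensional framework}\label{high}

A slab of half-width $r$ has the two negative transverse modes \eqref{xi}. Comparing its density of states with that of two half-spaces leads to the constant
\begin{equation}\label{theta}
\theta_d:=\inf_{r>0}\frac{\xi_+(r)^d+\xi_-(r)^d}2 .
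\end{equation}
Since $\xi_++\xi_-\ge G$, Lemma~\ref{G} gives $\theta_1=t_0/2$.

\begin{prop}\label{slab}
For every $d\ge1$ we have $\theta_d<1$, and there are boxes $B_k\subset\R^{d+1}$ with $\liminf_k\Sigma_k(B_k)\ge1/\theta_d$.
\end{prop}

\begin{prop}\label{fat}
Let $k$ tend to infinity along some sequence. Suppose that convex domains $\Omega_k$ with $|\partial\Omega_k|=1$ converge in the Hausdorff distance to a bounded convex domain $\Omega$. Then $\limsup_k\Sigma_k(\Omega_k)\le1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{D}]
The first assertion is Proposition~\ref{slab}. For the second, suppose that the inradii stay bounded below along a subsequence. Each of these domains contains the convex hull of its inscribed ball and any one of its points. Surface area is monotone on convex sets, so their diameters are bounded. After translation, Blaschke's selection theorem gives a further subsequence that converges to a convex domain. This contradicts Proposition~\ref{fat}.
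\end{proof}

\begin{proof}[Proof of Proposition~\ref{slab}]
For $r>1$ write $\xi_+=e^\alpha$ and $\xi_-=e^{-\beta}$. Then \eqref{xi} becomes
\[
\alpha=2\artanh e^{-2r\xi_+},\qquad\beta=2\artanh e^{-2r\xi_-}.
\]
The function $\artanh(x)/x$ is increasing, and $\xi_+-\xi_-\ge\alpha$. Hence $\beta/\alpha\ge e^{2r(\xi_+-\xi_-)}\ge1+2r\alpha$. As $r\to\infty$ we have $\alpha=O(e^{-2r})$, and so
\[
\xi_+^d+\xi_-^d\le e^{d\alpha}+e^{-d\alpha-2dr\alpha^2}=2+(d^2-2dr)\alpha^2+O(r\alpha^3).
\]
This is less than $2$ for large $r$. Thus $\theta_d<1$.

Now fix $r>0$ and let $B=(0,\ell)^d\times(-r,r)$ with $\ell\to\infty$. The Robin eigenvalues of $B$ are the sums $\tau+\nu_{j_1}+\dots+\nu_{j_d}$, where $\tau$ is a Robin eigenvalue of $(-r,r)$. By \eqref{inter}, a negative sum allows only $O(1)$ choices of $\tau$ and requires every $j_i$ to be $O(\ell)$. So the negative sums with some $j_i\le1$ number $O(\ell^{d-1})$.

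In the remaining ones $\tau=-\xi_\pm^2$, and $(j_i-1)_i$ is a point with positive integer coordinates in the ball of radius $\xi_\pm\ell/\pi$. Therefore
\[
N(B)\le W_d(\xi_+^d+\xi_-^d)\,\ell^d+O(\ell^{d-1}).
\]
We can thus choose $\ell$ so that $N(B)\le k$ and $W_d(\xi_+^d+\xi_-^d)\ell^d\sim k$. Then $\sigma_k(B)\ge1$ and $|\partial B|\ge2\ell^d$, so $\liminf_k\Sigma_k(B)\ge2/(\xi_+^d+\xi_-^d)$. A diagonal choice of $r$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fat}]
Surface area is continuous on convex bodies, so $|\partial\Omega|=1$. Fix $\varepsilon\in(0,1)$ and $T>1$.

Almost every $z\in\partial\Omega$ has a unique supporting hyperplane. Take coordinates $(x,y)\in\R^d\times\R$ centred at such a point, with $\Omega\subset\{y>0\}$. For all small $\rho$, the compact set
\[
\{|x|\le2\rho,\ \varepsilon\rho/4\le y\le\rho\}
\]
lies in $\Omega$. For large $k$ it lies in $\Omega_k$ too, and $\Omega_k\subset\{y>-\varepsilon\rho/4\}$. The lower boundary of $\Omega_k$ over $\{|x|\le2\rho\}$ is then the graph of a convex function $g_k$ with $|g_k|\le\varepsilon\rho/4$. Consequently $|\nabla g_k|\le\varepsilon$ on $\{|x|\le\rho\}$. The same holds for $\Omega$, so $|\partial\Omega\cap B(z,\rho)|\le(1+\varepsilon)\omega_d\rho^d$. By Vitali's covering theorem there are finitely many disjoint balls $B(z_i,\rho_i)$ of this kind with
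\[
\sum_i\omega_d\rho_i^d\ge\frac{1-\varepsilon}{1+\varepsilon}.
\]

Put $\xi:=\xi_-(T)$. For large $\sigma$, let $\psi(t):=e_-(T,T-\sigma t)$ on $[0,T/\sigma]$ and $\psi:=0$ beyond. Then
\[
\int\psi'^2-\sigma\psi(0)^2=-\xi^2\sigma^2\int\psi^2 .
\]
In each ball consider $u=\phi(x)\psi(y-g_k(x))$ with $\phi\in H^1_0(\{|x|<(1-\varepsilon)\rho_i\})$. For $\sigma$ large, independently of $k$, this function is supported in that ball. Moreover $|\nabla u|^2\le(1+\varepsilon)^2(|\nabla\phi|^2\psi^2+\phi^2\psi'^2)$. Hence
\[
\int_{\Omega_k}|\nabla u|^2-(1+\varepsilon)^2\sigma\int_{\partial\Omega_k}u^2\le(1+\varepsilon)^2\Big(\int\psi^2\Big)\int\big(|\nabla\phi|^2-\xi^2\sigma^2\phi^2\big)dx .
\]
Apply Weyl's law for the Dirichlet Laplacian to these finitely many fixed $d$-dimensional balls. It follows that $\Omega_k$ has at least
\[
(1-o(1))\,W_d\,\xi^d\sigma^d\,\frac{(1-\varepsilon)^{d+1}}{1+\varepsilon}
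\]
Steklov eigenvalues below $(1+\varepsilon)^2\sigma$ as $\sigma\to\infty$, uniformly in large $k$. Choosing $\sigma$ so that this number just exceeds $k$ gives
\[
\limsup_k\Sigma_k(\Omega_k)\le\frac{(1+\varepsilon)^{2d+1}}{(1-\varepsilon)^{d+1}\,\xi_-(T)^d}.
\]
Let $\varepsilon\to0$ and $T\to\infty$, and note that $\xi_-(T)\to1$.
\end{proof}

\appendix
\section{An oscillation estimate}\label{app}

The following bound is a standard use of the modified Pr\"ufer angle. We state it in a form that asks no regularity of the coefficients.

\begin{lem}\label{prufer}
Let $J=(x_0,x_1)$ be bounded. Let $P,V\in L^\infty(J)$ with $\inf P>0$, and let $\omega$ be a positive Lipschitz function on $\overline J$. Then the form $\int_J(P\phi'^2-V\phi^2)$ is negative definite on a subspace of $H^1_0(J)$ of dimension at least
\[
\frac1\pi\int_J\Big(\min\Big\{\frac\omega P,\frac V\omega\Big\}-\frac{|\omega'|}{2\omega}\Big)dx-1 .
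\]
\end{lem}

\beg{proof}
Let $\phi$ solve $(P\phi')'+V\phi=0$ with $\phi(x_0)=0$ and $(P\phi')(x_0)=1$. By Sturm's oscillation theorem \cite{Z}, the number of negative Dirichlet eigenvalues of the form equals the number of zeros of $\phi$ in $J$. Write $\omega\phi=R\sin\vartheta$ and $P\phi'=R\cos\vartheta$, with $R>0$ and $\vartheta(x_0)=0$. Then $\vartheta$ is absolutely continuous, and almost everywhere
\[
\vartheta'=\frac\omega P\cos^2\vartheta+\frac V\omega\sin^2\vartheta+\frac{\omega'}\omega\sin\vartheta\cos\vartheta\ge\min\Big\{\frac\omega P,\frac V\omega\Big\}-\frac{|\omega'|}{2\omega}.
\]
The function $\phi$ vanishes wherever $\vartheta\in\pi\mathbb Z$. So it has at least $\vartheta(x_1)/\pi-1$ zeros in $J$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABHN} A. Al Sayed, B. Bogosel, A. Henrot, F. Nacry, Maximization of the Steklov eigenvalues with a diameter constraint, \emph{SIAM J. Math. Anal.} 53 (2021).
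\bibitem{AM} W. Arendt, R. Mazzeo, Friedlander's eigenvalue inequalities and the Dirichlet-to-Neumann semigroup, \emph{Commun. Pure Appl. Anal.} 11 (2012).
\bibitem{BF} D. Bucur, P. Freitas, Asymptotic behaviour of optimal spectral planar domains with fixed perimeter, \emph{J. Math. Phys.} 54 (2013).
\bibitem{CZ} Z. Cheng, Y. Zhang, The polygonal Weinstock inequality and quantitative stability, arXiv:2611.32028.
\bibitem{CGGS} B. Colbois, A. Girouard, C. Gordon, D. Sher, Some recent developments on the Steklov eigenvalue problem, \emph{Rev. Mat. Complut.} 37 (2024).
\bibitem{FTY} X.-Q. Fan, L.-F. Tam, C. Yu, Extremal problems for Steklov eigenvalues on annuli, \emph{Calc. Var. Partial Differential Equations} 54 (2015).
\bibitem{FL} R. L. Frank, S. Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, arXiv:2410.04769.
\bibitem{FS} A. Fraser, R. Schoen, The first Steklov eigenvalue, conformal geometry, and minimal surfaces, \emph{Adv. Math.} 226 (2011).
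\bibitem{GKL} A. Girouard, M. Karpukhin, J. Lagac\'e, Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems, \emph{Geom. Funct. Anal.} 31 (2021).
\bibitem{GLPS} A. Girouard, J. Lagac\'e, I. Polterovich, A. Savo, The Steklov spectrum of cuboids, \emph{Mathematika} 65 (2019).
\bibitem{GP} A. Girouard, I. Polterovich, On the Hersch--Payne--Schiffer inequalities for Steklov eigenvalues, \emph{Funct. Anal. Appl.} 44 (2010).
\bibitem{GPs} A. Girouard, I. Polterovich, Spectral geometry of the Steklov problem, \emph{J. Spectr. Theory} 7 (2017).
\bibitem{GW} P. Gu, Y. Wan, Isodiametric-type upper bounds for Steklov eigenvalues, arXiv:2608.30807.
\bibitem{HPS} J. Hersch, L. E. Payne, M. M. Schiffer, Some inequalities for Stekloff eigenvalues, \emph{Arch. Rational Mech. Anal.} 57 (1975).
\bibitem{KLP} M. Karpukhin, J. Lagac\'e, I. Polterovich, Weyl's law for the Steklov problem on surfaces with rough boundary, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
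\bibitem{LD} D. T. Lee, R. L. Drysdale, Generalization of Voronoi diagrams in the plane, \emph{SIAM J. Comput.} 10 (1981).
\bibitem{LPPS} M. Levitin, L. Parnovski, I. Polterovich, D. Sher, Sloshing, Steklov and corners: asymptotics of Steklov eigenvalues for curvilinear polygons, \emph{Proc. Lond. Math. Soc.} 125 (2022).
\bibitem{PW} L. E. Payne, H. F. Weinberger, Some isoperimetric inequalities for membrane frequencies and torsional rigidity, \emph{J. Math. Anal. Appl.} 2 (1961).
\bibitem{P} L. Provenzano, Remarks on Weyl-type bounds for Steklov eigenvalues, arXiv:2608.09632.
\bibitem{PS} L. Provenzano, J. Stubbe, Weyl-type bounds for Steklov eigenvalues, \emph{J. Spectr. Theory} 9 (2019).
\bibitem{W} R. Weinstock, Inequalities for a classical eigenvalue problem, \emph{J. Rational Mech. Anal.} 3 (1954).
\bibitem{Y} C. K. Yap, An $O(n\log n)$ algorithm for the Voronoi diagram of a set of simple curve segments, \emph{Discrete Comput. Geom.} 2 (1987).
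\bibitem{Z} A. Zettl, \emph{Sturm--Liouville Theory}, American Mathematical Society, 2005.
\end{thebibliography}

\end{document}
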